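\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\Up{\Upsilon}
\def\vep{\varepsilon}
\def\pa{\partial}
\def\C{\mathcal{C}}
\def\N{\mathcal{N}}
\def\M{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\sX{\mathsf{X}}
\def\sY{\mathsf{Y}}
\def\Sing{\mathscr{S}}
\def\fg{\mathfrak{g}}
\def\tx{\tilde{x}}
\def\ty{\tilde{y}}
\def\tU{\tilde{U}}
\def\tV{\tilde{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\osc}{osc}

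\begin{document}

\title[The Singular Set in Generated Jacobian Equations]{Sharp Dimension Bounds for the Singular Set in Generated Jacobian Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the generating function is of class $C^{2,\alpha}$ and the target has $C^{0,\alpha}$ boundary, then solutions to the second boundary value problem for generated Jacobian equations are regular outside a closed set of dimension at most $n-\alpha/(1+\alpha)$, and that this bound is optimal. The bound improves with the smoothness of the data, and remains optimal, up to the value $n-2/3$ for $C^{3,1}$ generating functions. The bound $n-2/3$ also holds for optimal transport on every closed Riemannian manifold.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the size of the singular set for generated Jacobian equations. Given a \emph{generating function} $G=G(x,y,t)$, a function $u$ determines a map $T_u$ through the system
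\begin{equation}\label{eq:system}
D_xG(x,T_u(x),t)=\nabla u(x),\qquad G(x,T_u(x),t)=u(x).
\end{equation}
For probability densities $f$ and $g$ on open sets $\Om,\Up\subset\R^n$, the \emph{second boundary value problem} asks for $u$ such that $(T_u)_\#f=g$. This is a weak form of
\[
|\det\nabla T_u|=\frac{f}{g(T_u)},\qquad T_u(\Om)=\Up .
\]
The choice $G=c(x,y)-t$ gives the optimal transport problem with cost $-c$. Other choices arise in geometric optics and in economics (see \cite{T,GK}).

The theorems that give regularity everywhere assume a curvature condition on $G$ and a convexity condition on the domains \cite{C92,MTW,T,GK}, and neither can be dropped \cite{C92,L}. Without these conditions, Jhaveri \cite{J} showed that solutions are regular outside a closed set of measure zero. We determine how large the dimension of that set can be.

\subsection{Structure of $G$}\label{sec:structure}

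Throughout, $n\ge2$. If $s=k+\alpha$ with $k\ge0$ an integer and $\alpha\in(0,1]$, we set $\C^s:=C^{k,\alpha}$. Thus $\C^1=C^{0,1}$ and $\C^4=C^{3,1}$. An open set is of class $\C^s$ if, near each boundary point and after a rotation, it is the region above the graph of a $\C^s$ function.

Let $X,Y\subset\R^n$ and $\fg\subset X\times Y\times\R$ be open, and let $G\in C^2(X\times Y\times\R)$. As in \cite{T,GK,J}, we assume that
\begin{gather}
D_tG<0\ \text{ on } X\times Y\times\R, \tag{G-Mono}\\
(y,t)\mapsto(D_xG,G)(x,y,t)\ \text{ is injective on }\{(y,t):(x,y,t)\in\fg\}, \tag{G-Twist}\\
x\mapsto-(D_yG/D_tG)(x,y,t)\ \text{ is injective on }\{x:(x,y,t)\in\fg\}, \tag{G*-Twist}\\
\det\big(D_{xy}G-D_{xt}G\otimes D_yG/D_tG\big)\ne0\ \text{ on }\fg. \tag{G-Nondeg}
\end{gather}
A function $u:\Om\to\R$ is \emph{$G$-convex} if every $x\in\Om$ has a \emph{focus}, that is, a pair $(y,t)$ with $(x,y,t)\in\fg$ such that $G(\cdot,y,t)\le u$ in $\Om$, with equality at $x$. We always require that these triples can be chosen in a compact subset of $\fg$. This requirement is not listed in \cite{J}, but it is what provides the semiconvexity of $u$ and of its transform used there. In optimal transport it holds whenever the structure conditions hold near $\overline\Om\times\overline\Up$.

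Where $u$ is differentiable, the focus is unique and solves \eqref{eq:system}, so $T_u$ is defined almost everywhere. We set
\[
\gamma:=(\Id,T_u)_\#(f\,dx)\qquad\text{and}\qquad\Gamma:=\spt\gamma ,
\]
and we call $x$ and $y$ \emph{partners} if $(x,y)\in\Gamma$.

\subsection{Statement of Main Results}

Let $\N_r(E)$ denote the $r$-neighborhood of a set $E$.

\begin{theorem}\label{thm:main}
Let $\sigma\in(0,2]$, and let $G\in\C^{2+\sigma}_{\rm loc}$ and $\fg$ be as in Section~\ref{sec:structure}. Let $f$ and $g$ be continuous probability densities, bounded away from zero and infinity, on bounded open sets $\Om\subset X$ and $\Up\subset Y$. Let $u$ be $G$-convex with $(T_u)_\#f=g$. Then there are relatively closed null sets $\Sing_\Om\subset\Om$ and $\Sing_\Up\subset\Up$ such that $T_u:\Om\setminus\Sing_\Om\to\Up\setminus\Sing_\Up$ is a homeomorphism which, with its inverse, is of class $C^{0,\beta}_{\rm loc}$ for all $\beta<1$, and the following hold.
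\begin{enumerate}
\item[(i)] If $K\subset\Om$ and $L\subset\Up$ are compact, then the set $\Sing$ of points of $\Sing_\Om\cap K$ that have a partner in $L$ satisfies
\begin{equation}\label{eq:mink}
|\N_r(\Sing)|\le C\,r^{\frac{\sigma}{1+\sigma}}\qquad\forall r\in(0,1),
\end{equation}
with $C$ independent of $r$.
\item[(ii)] If $\Up$ is of class $\C^\sigma$ and $g$ is uniformly continuous, then \eqref{eq:mink} holds with $\Sing=\Sing_\Om\cap K$. In particular, $\Sing_\Om$ has locally finite $\mathcal H^{n-\sigma/(1+\sigma)}$-measure in $\Om$, and
\[
\dim_{\mathcal H}\Sing_\Om\le n-\frac{\sigma}{1+\sigma}.
\]
\item[(iii)] If $G\in C^{k+2,\alpha}_{\rm loc}(\Om\times\Up\times\R)$ and $f,g\in C^{k,\alpha}_{\rm loc}$ for some $k\ge0$ and $\alpha\in(0,1)$, then $T_u:\Om\setminus\Sing_\Om\to\Up\setminus\Sing_\Up$ is a diffeomorphism of class $C^{k+1,\alpha}_{\rm loc}$.
\end{enumerate}
Statements {\rm(i)} and {\rm(ii)} also hold with the roles of $(\Om,f)$ and $(\Up,g)$ exchanged.
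\end{theorem}

Part (i) assumes nothing about the domains. Part (ii) needs some hypothesis on $\pa\Up$, since otherwise $\Sing_\Om$ can have dimension $n$ (Remark~\ref{rmk:boundary}). In contrast to \cite{J}, the singular sets do not depend on $\beta$. The exponent is optimal in both parts, for every $\sigma\in(0,2]$, and already in optimal transport.

\begin{theorem}\label{thm:sharp}
For every $\sigma>0$ there are problems as in Theorem~\ref{thm:main}, with $G=c(x,y)-t$, $c\in\C^{2+\sigma}_{\rm loc}$, and constant densities, in which the closure in $\Om$ of the set of discontinuities of $T_u$ has Hausdorff dimension exactly $n-\sigma/(1+\sigma)$. Either of the following can be arranged:
\begin{enumerate}
\item[(a)] $\fg=\R^{2n+1}$, and this dimension is attained by a set $\Sing$ as in Theorem~\ref{thm:main}{\rm(i)};
\item[(b)] $\Om=\Up$ is a connected domain with smooth boundary.
\end{enumerate}
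\end{theorem}

The method also covers the Riemannian cost, which is not smooth at the cut locus.

\begin{theorem}\label{thm:manifold}
Let $f$ and $g$ be positive continuous probability densities on a smooth closed Riemannian manifold of dimension $n$. The optimal map for the cost $\dist^2/2$ is a homeomorphism, of class $C^{0,\beta}_{\rm loc}$ for all $\beta<1$, between the complements of two closed sets of Hausdorff dimension at most $n-2/3$. If $f,g\in C^{k,\alpha}$, it is a $C^{k+1,\alpha}_{\rm loc}$ diffeomorphism between these complements.
\end{theorem}

Partial regularity with a singular set of measure zero was proved for the quadratic cost by Figalli \cite{F10} and Figalli and Kim \cite{FK}, and later by a variational method in \cite{GO}. De Philippis and Figalli \cite{DF} treated general costs and Riemannian manifolds, and Jhaveri \cite{J} treated generated Jacobian equations. The problem of estimating the singular set more finely is raised in \cite{DF14}, and Kitagawa and McCann \cite{KM} record the conjecture that the closure of the discontinuity set has dimension at most $n-1$. For the quadratic cost and smooth domains, the bound $n-1$ was recently proved by Chen, Li, Li, Liu, and Wu \cite{CLLLW}. In that case all singular points have a partner on $\pa\Up$, and their bound is stronger than ours. For general costs, where singularities also form in the interior, we know of no earlier bound below $n$.

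Theorem~\ref{thm:sharp} shows that the bound $n-1$ fails in every class of costs of finite smoothness. Together with Theorem~\ref{thm:main}, it gives the exact answer from $C^{2,\alpha}$, the class considered in \cite{DF,J}, up to $C^{3,1}$. We do not settle the range $\sigma>2$, where the optimal bound lies between $n-\sigma/(1+\sigma)$ and $n-2/3$. In particular, it remains open whether $n-1$ holds for $C^\infty$ data.

The exponent has a short explanation. Off a set of measure $C/\Lambda$, both $u$ and its transform are touched from above by paraboloids of opening $\Lambda$. At such a point, the sections of height $h$ lie between balls of radii $r\approx(h/\Lambda)^{1/2}$ and $d\approx(\Lambda h)^{1/2}$. In suitable coordinates $G$ is bilinear on these sections up to an error $d^{2+\sigma}$. We show that $u$ is regular in a ball of radius comparable to $r$ as soon as $d^{2+\sigma}\ll h$, which allows $1/\Lambda\approx r^{\sigma/(1+\sigma)}$. The difficulty is that the sections are very eccentric, need not be convex, and might be cut by $\pa\Up$ or by distant parts of $\Gamma$. We handle this with an error estimate of product form that holds at all distances (Lemma~\ref{lem:expansion}), and with a blow-up whose limit may take the value $+\infty$.

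Several ideas are borrowed. Combining a weak-type estimate with an $\vep$-regularity theorem to bound a singular set is the scheme of Armstrong, Silvestre, and Smart \cite{ASS}. Hessian measures are used for dimension bounds in \cite{Mo,CLLLW}. The iteration with slowly growing eccentricity comes from \cite{C90,DF}, and our coordinates are a variant of the exponential coordinates of \cite{T,GK}. Part (iii) is reduced to the local theorem of \cite{J}. The Cantor set behind Theorem~\ref{thm:sharp} is the usual one showing that Sard's theorem is sharp (see \cite[Section 3.4]{Fe}).

\subsection{Organization}
Section~\ref{sec:prelim} collects the basic estimates and definitions. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from two local results, which are proved in Sections~\ref{sec:C1b} and \ref{sec:HR}. Theorems~\ref{thm:manifold} and \ref{thm:sharp} are proved in Sections~\ref{sec:manifold} and \ref{sec:sharp}.

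\section{Preliminaries}\label{sec:prelim}

\subsection{Duality}

Let $u$ be as in Theorem~\ref{thm:main}. It is the supremum of a compact family of functions $G(\cdot,y,t)$, so it extends to a Lipschitz function on $\overline\Om$. Let $(x,y)\in\Gamma$. Passing to the limit along foci, we find $t$ such that $(x,y,t)\in\fg$ and $G(\cdot,y,t)$ touches $u$ from below at $x$. By (G-Mono), $t$ depends only on $y$, and we call it $v(y)$. This defines a bounded function on $\overline\Up$. It is Lipschitz, because $G(x,y',v(y'))\le u(x)=G(x,y,v(y))$ implies $v(y')\ge v(y)-C|y-y'|$. With $G$ and its derivatives evaluated at $(x,y,v(y))$, set
\[
\Phi(x,y):=u(x)-G,\qquad \lambda(x,y):=-D_tG,\qquad p(x,y):=D_xG,\qquad q(x,y):=-D_yG/D_tG .
\]

We shall use only the following properties. We state them in slightly greater generality for the sake of Section~\ref{sec:manifold}, and we call data satisfying them a \emph{configuration}.
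\begin{enumerate}
\item[(S1)] $\cX,\cY\subset\R^n$ are compact, and $\Om\subset\cX$ and $\Up\subset\cY$ are open in $\R^n$. The function $G$ has finite $\C^{2+\sigma}(\R^{2n+1})$-norm, $u$ and $v$ are Lipschitz on $\R^n$, and $\Phi\ge0$ and $\lambda>0$ on $\cX\times\cY$.
\item[(S2)] $\gamma$ is a finite measure on $\cX\times\cY$, and $\Phi=0$ on $\Gamma=\spt\gamma$. On $\Om$ and $\Up$, the marginals of $\gamma$ have continuous densities $f$ and $g$, bounded away from zero and infinity.
\item[(S3)] Let $(x_0,y_0)\in\Gamma\cap(\overline\Om\times\overline\Up)$. Then (G-Nondeg) holds at $(x_0,y_0,v(y_0))$. The only $y\in\cY$ with $\Phi(x_0,y)=0$ and $p(x_0,y)=p(x_0,y_0)$ is $y_0$. The only $x\in\cX$ with $\Phi(x,y_0)=0$ and $q(x,y_0)=q(x_0,y_0)$ is $x_0$.
\end{enumerate}
In the setting of Theorem~\ref{thm:main}, take $\cX=\overline\Om$ and $\cY=\overline\Up$. The pairs in $\cX\times\cY$ with $(x,y,v(y))\notin\fg$ form a compact set disjoint from $\Gamma$. Subtract from $G$ a smooth function $\chi(x,y)\ge0$ that is positive on this set and vanishes near $\Gamma$. At any zero of the new $\Phi$ we have $\chi=0$, $D\chi=0$, and $(x,y,v(y))\in\fg$, so (S3) follows from the structure conditions. After cutting off $G$ and extending $u$ and $v$, we have a configuration.

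From now on, $c$ and $C$ denote positive constants depending only on the configuration, and $z_i$ stands for $(x_i,y_i)$. By (S2), every point of $\Om$ or $\Up$ has a partner. For $z_0\in\Gamma\cap(\overline\Om\times\overline\Up)$, $x\in\cX$, and $y\in\cY$, we have
\begin{equation}\label{eq:twist}
\begin{aligned}
|y-y_0|&\le C\big(|p(x_0,y)-p(x_0,y_0)|+\Phi(x_0,y)\big),\\
|x-x_0|&\le C\big(|q(x,y_0)-q(x_0,y_0)|+\Phi(x,y_0)\big).
\end{aligned}
\end{equation}
Near $z_0$ this follows from (G-Nondeg), which says that the maps in (G-Twist) and (G*-Twist) have invertible differentials. Away from $z_0$ it follows from (S3) and compactness.

\subsection{A Bilinear Expansion}

Given a base point $z_0\in\Gamma\cap(\overline\Om\times\overline\Up)$, define
\[
\lambda_0:=\lambda(x_0,y_0),\qquad U(x):=\frac{\Phi(x,y_0)}{\lambda(x,y_0)},\qquad V(y):=\frac{\Phi(x_0,y)}{\lambda_0},\qquad Q(x):=q(x,y_0)-q(x_0,y_0).
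\]
Let $M:=DQ(x_0)$ and $\bar\sigma:=\min\{\sigma,1\}$. Then $|M|+|M^{-1}|\le C$, and $|DQ(x)-M|\le C|x-x_0|^{\bar\sigma}$ near $x_0$.

\begin{lemma}\label{lem:expansion}
There is a Lipschitz map $P:\R^n\to\R^n$, with $P(y_0)=0$ and $|DP(y)-\Id|\le C|y-y_0|^{\bar\sigma}$ almost everywhere, such that for all $(x,y)\in\cX\times\cY$ and $d>0$,
\begin{equation}\label{eq:expansion}
\bigg|\frac{\Phi(x,y)}{\lambda(x,y_0)}-U(x)-V(y)+Q(x)\cdot P(y)\bigg|\le Cd^{2+\sigma}\bigg(1+\frac{|x-x_0|^2}{d^2}\bigg)\bigg(1+\frac{|y-y_0|^2}{d^2}\bigg).
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega=(y,t)$ and $\omega_0=(y_0,v(y_0))$. Set $F(x,\omega):=G(x,\omega)-G(x,\omega_0)$ and $J(\omega):=(F,D_xF)(x_0,\omega)\in\R^{n+1}$. By (G-Nondeg), $DJ(\omega_0)$ is invertible. The map $W:=DJ(\omega_0)^{-1}J$ is of class $\C^{1+\sigma}$, with $W(\omega_0)=0$ and $DW(\omega_0)=\Id$. Let
\[
\mathcal E(x,\omega):=F(x,\omega)-D_\omega G(x,\omega_0)\cdot W(\omega).
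\]
By the choice of $W$, both $\mathcal E$ and $D_x\mathcal E$ vanish when $x=x_0$. Hence $\mathcal E=\mathsf R\mathcal E$, where $\mathsf R$ subtracts from a function of $x$ its first-order Taylor polynomial at $x_0$.

Put $a=|x-x_0|$ and $b=|\omega-\omega_0|$, which we may assume bounded. If $\sigma\le1$, then $|\mathsf RF|\le Ca^2b^\sigma$, $|\mathsf RD_\omega G(\cdot,\omega_0)|\le Ca^{1+\sigma}$, and $|W|\le Cb$. If $\sigma>1$, we write
\[
\mathcal E=\mathsf R\big[F-D_\omega G(\cdot,\omega_0)\cdot(\omega-\omega_0)\big]-\mathsf R\big[D_\omega G(\cdot,\omega_0)\big]\cdot\big(W-(\omega-\omega_0)\big),
\]
and the two terms are at most $Ca^2b^\sigma$ and $Ca^2b^2\le Ca^2b^\sigma$. In both cases $|\mathcal E|$ is bounded by monomials $Ca^ib^j$ with $i,j\in[0,2]$ and $i+j=2+\sigma$. Each of them is at most $Cd^{2+\sigma}(1+a^2/d^2)(1+b^2/d^2)$.

Now take $\omega=(y,v(y))$, so that $b\le C|y-y_0|$, and write $W(y,v(y))=(P(y),P_{n+1}(y))$. The bound on $DP$ holds because $v$ is Lipschitz. Since $\Phi(x,y)=\Phi(x,y_0)-F$ and $D_\omega G(x,\omega_0)=\lambda(x,y_0)(q(x,y_0),-1)$,
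\[
\frac{\Phi(x,y)+\mathcal E}{\lambda(x,y_0)}=U(x)-q(x,y_0)\cdot P(y)+P_{n+1}(y).
\]
At $x=x_0$ this reads $V=P_{n+1}-q(x_0,y_0)\cdot P$. Subtracting gives \eqref{eq:expansion}.
\end{proof}

We fix $\rho_0>0$, independent of $z_0$, such that $Q$ and $P$ are bi-Lipschitz on $B_{\rho_0}(x_0)$ and $B_{\rho_0}(y_0)$, with images containing $B_c$. The symbols $Q^{-1}$ and $P^{-1}$ refer to these restrictions.

\subsection{A Weak-type Estimate}

Let $w$ be convex and let $\ell$ be a supporting affine function at $x_0$. The mean value formula for the nonnegative subharmonic function $w-\ell$ gives
\begin{equation}\label{eq:meanvalue}
\sup_{B_r(x_0)}(w-\ell)\le C\int_0^{2r}\rho^{1-n}\,\Delta w(B_\rho(x_0))\,d\rho .
\end{equation}

\begin{lemma}\label{lem:weak}
For every $\Lambda\ge1$ there are Borel sets $E_\Lambda\subset\Om$ and $E^*_\Lambda\subset\Up$, with $|E_\Lambda|+|E^*_\Lambda|\le C/\Lambda$, such that the following hold whenever $z_0\in\Gamma$ and $x_0\in\Om\setminus E_\Lambda$.
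\begin{enumerate}
\item[(a)] If $y_0\in\Up\setminus E^*_\Lambda$, then $|x-x_0|^2\le\Lambda U(x)$ on $\cX$ and $U(x)\le\Lambda|x-x_0|^2$ on $\Om$. Likewise, $|y-y_0|^2\le\Lambda V(y)$ on $\cY$ and $V(y)\le\Lambda|y-y_0|^2$ on $\Up$.
\item[(b)] If $z_1\in\Gamma\cap(\Om\times\Up)$, then $|y_1-y_0|^2\le C\Lambda|x_1-x_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (a) with $C\Lambda$ in place of $\Lambda$. For $x,x'\in\cX$ and $y,y'\in\cY$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{aligned}
0\le\Phi(x',y)&=\Phi(x,y)+u(x')-u(x)-p(x,y)\cdot(x'-x)+O(|x'-x|^2),\\
0\le\Phi(x,y')&=\Phi(x,y)+\lambda(x,y)\big(v(y')-v(y)-q(x,y)\cdot(y'-y)\big)+O(|y'-y|^2).
\end{aligned}
\end{equation}
With $C_1$ large and the maxima taken over $(x,y)\in\cX\times\cY$, define on $\R^n$
\begin{align*}
\hat u(x')&:=\max\big\{u(x)-\Phi(x,y)+p(x,y)\cdot(x'-x)-C_1|x'-x|^2+C_1|x'|^2\big\},\\
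\hat v(y')&:=\max\big\{v(y)-\Phi(x,y)/\lambda(x,y)+q(x,y)\cdot(y'-y)-C_1|y'-y|^2+C_1|y'|^2\big\}.
\end{align*}
These are maxima of affine functions with bounded slopes. By \eqref{eq:taylor}, $\hat u=u+C_1|\cdot|^2$ on $\Om$ and $\hat v=v+C_1|\cdot|^2$ on $\Up$.

Apply the Hardy--Littlewood maximal inequality to the measure $\Delta\hat u$, and use \eqref{eq:meanvalue} for $r\le1$ and the Lipschitz bound for $r>1$. We obtain a set $E_\Lambda$ of measure at most $C/\Lambda$ such that each $x_0\in\Om\setminus E_\Lambda$ admits an affine function $\ell$ with $0\le\hat u-\ell\le\Lambda|\cdot-x_0|^2$ on $\R^n$. Any affine $\ell'\le\hat u$ then satisfies $|\nabla\ell'-\nabla\ell|^2\le4\Lambda(\hat u-\ell')(x_0)$. Taking for $\ell'$ the functions indexed by $(x_0,y_0)$ and by $(x_0,y)$, we get $\nabla\ell=p(x_0,y_0)+2C_1x_0$ and
\begin{equation}\label{eq:pbound}
|p(x_0,y)-p(x_0,y_0)|^2\le4\Lambda\,\Phi(x_0,y)\qquad\forall y\in\cY .
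\end{equation}
The lower bound for $V$ follows from \eqref{eq:pbound} and \eqref{eq:twist}, and the upper bound for $U$ from \eqref{eq:taylor}. The same argument for $\hat v$ defines $E^*_\Lambda$ and completes the proof of (a).

For (b), note that $\Phi(x_0,y_1)+\Phi(x_1,y_0)\le C|x_1-x_0|$. Then apply \eqref{eq:twist} at $z_1$ with $y=y_0$, and \eqref{eq:pbound} with $y=y_1$.
\end{proof}

\subsection{Regular Pairs}

We measure the distance to $\pa\Up$ with a function $\varrho$, chosen together with an exponent $s$ in one of two ways.
\begin{enumerate}
\item[(D1)] In any configuration, we may take $\varrho:=\dist(\cdot,\R^n\setminus\Up)$ and $s:=1$.
\item[(D2)] In the setting of Theorem~\ref{thm:main}, if $\sigma>1$ and $\Up$ is of class $\C^\sigma$, we may take $s:=\sigma$ and a function $\varrho\in\C^\sigma(\R^n)$ with $\Up=\{\varrho>0\}$ and $\nabla\varrho\ne0$ on $\pa\Up$.
\end{enumerate}
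Constants may depend on this choice. In both cases $\varrho\ge0$ on $\cY$, and
\begin{equation}\label{eq:rho}
|\varrho(y)-\varrho(y_0)-\nu\cdot P(y)|\le C|y-y_0|^s\qquad\forall y\in\cY\cup B_{\rho_0}(y_0),
\end{equation}
where $\nu=0$ in case (D1) and $\nu=\nabla\varrho(y_0)$ in case (D2).

\begin{definition}\label{def}
Let $z_0\in\Gamma\cap(\Om\times\Up)$, $\Lambda,\mu\ge1$, $h,\vep>0$, and $d:=(\Lambda h)^{1/2}$.
\begin{enumerate}
\item $z_0$ is \emph{$(\Lambda,h)$-pinched} if $|x-x_0|^2\le\Lambda(U(x)+h)$ on $\cX$ and $|y-y_0|^2\le\Lambda(V(y)+h)$ on $\cY$.
\item $z_0$ is \emph{$(\mu,h)$-round} if there is an invertible matrix $A$ such that, in the coordinates
\begin{equation}\label{eq:coords}
\tx:=h^{-1/2}A^{-1}Q(x),\qquad\ty:=h^{-1/2}A^{T}P(y),
\end{equation}
the convex hulls of $\{\tx:x\in\cX,\ U(x)\le\mu h\}$ and $\{\ty:y\in\cY,\ V(y)\le\mu h\}$ both contain $B_1$.
\item $(z_0,\Lambda,h)$ is \emph{$\vep$-small} if
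\[
\Lambda d^\sigma\le\vep,\qquad d\le\vep\dist(x_0,\pa\Om),\qquad d^s\le\vep\varrho(y_0),\qquad\osc_{\Om\cap B_{\sqrt d}(x_0)}f+\osc_{\Up\cap B_{\sqrt d}(y_0)}g\le\vep .
\]
It is \emph{$\vep$-admissible} if, in addition, $z_0$ is $(\Lambda,h)$-pinched and $(4n,h)$-round.
\item $z_0$ is \emph{regular} if for every $\vep>0$ some triple $(z_0,\Lambda,h)$ is $\vep$-admissible.
\end{enumerate}
\end{definition}

For a fixed $z_0$, the last three smallness conditions hold as soon as $d$ is small enough. Hence the notion of a regular pair does not depend on $\varrho$, and it is symmetric in $x$ and $y$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We rely on Theorem~\ref{thm:eps} below, which provides constants $\vep_0,c_0>0$ and says two things. First, the regular pairs form the graph of a homeomorphism $T:\Om'\to\Up'$ between open sets, which with its inverse is $C^{0,\beta}_{\rm loc}$ for all $\beta<1$, and points of $\Om'$ and $\Up'$ have no other partners. Second,
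\begin{equation}\label{eq:criterion}
\begin{gathered}
\text{if }z_0\in\Gamma,\ x_0\in\Om\setminus E_\Lambda,\ y_0\in\Up\setminus E^*_\Lambda,\text{ and }(z_0,\Lambda,h)\text{ is $\vep_0$-small,}\\
\text{then every }z_1\in\Gamma\text{ with }|x_1-x_0|\le c_0(h/\Lambda)^{1/2}\text{ is regular.}
\end{gathered}
\end{equation}

Set $\Sing_\Om:=\Om\setminus\Om'$ and $\Sing_\Up:=\Up\setminus\Up'$. For $\gamma$-almost every $z_0$ there is $\Lambda$ with $x_0\in\Om\setminus E_\Lambda$ and $y_0\in\Up\setminus E^*_\Lambda$. Taking $h$ small in \eqref{eq:criterion}, we see that $z_0$ is regular. So $\Sing_\Om$ and $\Sing_\Up$ are null sets. In $\Om'$ we have $\nabla u=p(x,T(x))$ almost everywhere. Hence $u\in C^1(\Om')$ and $T_u=T$ there. Part (iii) is Theorem~\ref{thm:HR}.

To prove (i) and (ii), let $r$ be small, and choose $\Lambda$ and $h$ so that
\[
c_0(h/\Lambda)^{1/2}=r\qquad\text{and}\qquad\Lambda d^\sigma=\vep_0,\qquad\text{where }d=(\Lambda h)^{1/2}.
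\]
Then $d=\Lambda r/c_0$. Thus $d\to0$ as $r\to0$, and both $1/\Lambda$ and $d^\sigma$ are constant multiples of $r^{\sigma/(1+\sigma)}$.

\emph{Part} (i). We use (D1). Let $z_0\in\Gamma$ with $x_0\in\N_r(\Sing)$. There is a pair $z_1\in\Gamma\cap(K\times L)$ that is not regular and has $|x_1-x_0|<r$. We claim that $x_0\in E_\Lambda$ or $y_0\in E^*_\Lambda$. If $x_0\notin E_\Lambda$, then $|y_0-y_1|^2\le Cd$ by Lemma~\ref{lem:weak}(b). So, for small $r$, the pair $z_0$ lies in a fixed compact subset of $\Om\times\Up$, and $(z_0,\Lambda,h)$ is $\vep_0$-small. If also $y_0\notin E^*_\Lambda$, then \eqref{eq:criterion} makes $z_1$ regular, a contradiction. The claim gives
\[
c\,|\N_r(\Sing)|\le\gamma(\N_r(\Sing)\times\cY)\le\gamma(E_\Lambda\times\cY)+\gamma(\cX\times E^*_\Lambda)\le C/\Lambda\le Cr^{\frac\sigma{1+\sigma}} .
\]
This argument is valid in any configuration.

\emph{Part} (ii). We use (D1) if $\sigma\le1$ and (D2) if $\sigma>1$. Let $Z:=\{y\in\overline\Up:\vep_0\varrho(y)<d^s\}$. Since $\Up$ is of class $\C^\sigma$, in both cases $|Z|\le Cd^\sigma$. If $z_0\in\Gamma$, $x_0\in\N_r(K)$, $y_0\notin Z$, and $r$ is small, then $(z_0,\Lambda,h)$ is $\vep_0$-small, because $g$ is uniformly continuous. By \eqref{eq:criterion}, every $z_0\in\Gamma$ with $x_0\in\N_r(\Sing_\Om\cap K)$ therefore has $x_0\in E_\Lambda$ or $y_0\in E^*_\Lambda\cup Z$. As above,
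\[
|\N_r(\Sing_\Om\cap K)|\le C(1/\Lambda+d^\sigma)\le Cr^{\frac\sigma{1+\sigma}} .
\]
It follows that $\Sing_\Om\cap K$ is covered by $Cr^{-n+\sigma/(1+\sigma)}$ balls of radius $r$, which bounds its Hausdorff measure.

Lemmas~\ref{lem:expansion} and \ref{lem:weak} treat $x$ and $y$ alike, apart from the matrix $M$ and the positive Lipschitz factor $\lambda$, which affect none of the arguments. Exchanging the variables gives the statements for $\Sing_\Up$. \qed

\section{$C^{1,\beta}$-regularity}\label{sec:C1b}

In this section we work in an arbitrary configuration and prove the following $\vep$-regularity theorem.

\begin{theorem}\label{thm:eps}
There are $\vep_0,c_0>0$ such that \eqref{eq:criterion} holds. The regular pairs form the graph of a homeomorphism $T:\Om'\to\Up'$ between open sets $\Om'\subset\Om$ and $\Up'\subset\Up$. Both $T$ and $T^{-1}$ are $C^{0,\beta}_{\rm loc}$ for all $\beta<1$, and each point of $\Om'$ or $\Up'$ has exactly one partner.
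\end{theorem}

The main step is to show that a pinched and round pair is close to the quadratic model, however large $\Lambda$ is.

\begin{proposition}\label{prop:flat}
For every $\mu\ge1$ there is $C_\mu$ with the following property. Given $\eta\in(0,1)$ and $R\ge20$, there is $\vep>0$ such that, if $z_0$ is $(\Lambda,h)$-pinched and $(\mu,h)$-round and $(z_0,\Lambda,h)$ is $\vep$-small, then for some matrix $A$ with $|A|+|A^{-1}|\le C_\mu\Lambda^{1/2}$ the maps
\begin{equation}\label{eq:XY}
\sX(\xi):=Q^{-1}(h^{1/2}A\xi),\qquad\sY(\zeta):=P^{-1}(h^{1/2}A^{-T}\zeta)
\end{equation}
are defined on $B_R$ and satisfy:
\begin{enumerate}
\item[(a)] $\sX(B_R)\subset\Om$, and $\varrho\ge\varrho(y_0)/2$ on $\sY(B_R)$, so that $\sY(B_R)\subset\Up$;
\item[(b)] $\big|\Phi(\sX(\xi),\sY(\zeta))/(\lambda_0h)-\tfrac12|\xi-\zeta|^2\big|\le\eta$ for all $\xi,\zeta\in B_R$;
\item[(c)] for all $\xi\in B_2$, $x\in\cX\setminus\sX(B_R)$, and $y\in\cY\setminus\sY(B_R)$,
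\[
\Phi(\sX(\xi),y)\ge c\,(V(y)+h)\qquad\text{and}\qquad\Phi(x,\sY(\xi))\ge c\,(U(x)+h).
\]
\end{enumerate}
\end{proposition}

The proof uses a version of the J\"orgens--Calabi--Pogorelov theorem for functions that may be infinite.

\begin{lemma}\label{lem:liouville}
Let $\phi,\psi:\R^n\to[0,\infty]$ be Legendre transforms of one another, vanishing at $0$ and at most $\mu$ on $B_1$. Let $D$ and $D^*$ be the interiors of their domains. If $(\nabla\phi)_\#(\kappa\mathbf 1_D)=\mathbf 1_{D^*}$ for some $\kappa>0$, then $\phi(\xi)=\frac12S\xi\cdot\xi$ on $\R^n$ for a positive definite matrix $S$ with $|S|,|S^{-1}|\le2\mu$.
\end{lemma}

\begin{proof}
We have $\pa\phi(D)\subset\overline{D^*}$ and $|\pa D^*|=0$, and almost every $\zeta$ is a subgradient of $\phi$ at no more than one point. Hence $\det D^2\phi=\kappa$ in $D$ in the Alexandrov sense. Also, $\phi(\xi)\ge|\xi|-\mu$, because $\psi\le\mu$ on $B_1$.

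Suppose that $\phi(\xi_0)<\infty$ for some $\xi_0\in\pa D$, and let $e$ be an outer normal to $D$ at $\xi_0$. Then $\psi$ is finite on the open half-cylinder $Z:=B_{1/2}+\R_+e$, so $Z\subset D^*$. If $\nabla\phi(\xi)=\zeta+te$ with $|\zeta|<1/2$ and $t\ge0$, then
\[
\phi(\xi_0)\ge\phi(\xi)+\zeta\cdot(\xi_0-\xi)\ge\tfrac12|\xi|-\mu-|\xi_0| .
\]
So $(\nabla\phi)^{-1}(Z)$ is bounded. This is impossible, as its measure is $|Z|/\kappa=\infty$.

Thus $\phi=\infty$ on $\pa D$. By lower semicontinuity, every section $S_t:=\{\phi<t\}$ is compactly contained in $D$, and $\phi=t$ on $\pa S_t$. After normalizing $S_{2t}$ by John's lemma, Alexandrov's maximum principle shows that $S_t$ lies at a distance at least $c(n)$ from $\pa S_{2t}$. Hence $(1+c'(n))S_t\subset S_{2t}$ for all $t>0$, and $D=\R^n$. A convex Alexandrov solution of $\det D^2\phi=\kappa$ on $\R^n$ is a quadratic polynomial (see \cite[Section 4.3]{F17}). The form of $\phi$ and the bounds on $S$ follow from the hypotheses.
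\end{proof}

We also use three facts about epi-convergence of lower semicontinuous convex functions $\phi_j\ge0$ with $\phi_j(0)=0$ \cite[Theorems 7.6, 7.17, and 11.34]{RW}. Such a sequence has an epi-convergent subsequence. The convergence is locally uniform in the interior of the domain of the limit $\phi$. The Legendre transforms $\phi_j^*$ epi-converge to $\phi^*$. Here epi-convergence means that $\liminf\phi_j(\xi_j)\ge\phi(\xi)$ whenever $\xi_j\to\xi$, and that for each $\xi$ there is a sequence $\xi_j\to\xi$ with $\phi_j(\xi_j)\to\phi(\xi)$.

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Consider a sequence of triples $(z_0,\Lambda,h)$ that satisfy the hypotheses with $\vep=\vep_j\to0$. It suffices to prove the conclusion for large $j$ along a subsequence, with $C_\mu$ independent of the sequence. We mostly omit the index $j$. Note that $d\to0$. There are five steps.

\medskip
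\emph{-- Step 1: Normalization.}
Let $A$ be the matrix given by roundness, and use the notation \eqref{eq:coords} and \eqref{eq:XY}. By pinching, $Q(\{U\le\mu h\})$ and $P(\{V\le\mu h\})$ lie in a ball of radius $C\mu^{1/2}d$. So $|A|+|A^{-1}|\le C(\mu\Lambda)^{1/2}$. On any fixed ball, $\sX$ and $\sY$ are therefore defined for large $j$ and are $C\mu^{1/2}d$-Lipschitz, and $\sX$ takes values in $\Om$. Set
\[
\tU:=U/h,\qquad\tV:=V/h,\qquad a(x):=1+|x-x_0|^2/d^2,\qquad b(y):=1+|y-y_0|^2/d^2 .
\]
By pinching, $a\le2+\tU$ on $\cX$ and $b\le2+\tV$ on $\cY$. Moreover, $a\circ\sX$ and $b\circ\sY$ are bounded on each fixed ball, uniformly in $j$. Since $d^{2+\sigma}/h=\Lambda d^\sigma$, Lemma~\ref{lem:expansion} and \eqref{eq:rho} give, with $\delta=C\vep_j$,
\begin{align}
\tx\cdot\ty&\le\tU+\tV+\delta ab&&\text{on }\cX\times\cY,\label{eq:upper}\\
\tx\cdot\ty&\ge\tU+\tV-\delta ab&&\text{on }\Gamma,\label{eq:lower}\\
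|\varrho/\varrho(y_0)-1-\tilde\nu\cdot\ty|&\le\delta b&&\text{on }\cY\cup B_{\rho_0}(y_0),\label{eq:half}
\end{align}
where $\tilde\nu:=h^{1/2}A^{-1}\nu/\varrho(y_0)$. In \eqref{eq:half} we used $s\le2$.

\medskip
\emph{-- Step 2: The limits are Legendre transforms of one another.}
Let $\phi_j$ be the function whose epigraph is the closed convex hull of $\{(\tx,t):x\in\cX,\ t\ge\tU(x)\}$, and define $\psi_j$ in the same way from $\ty$ and $\tV$. These functions are nonnegative, vanish at $0$, and are at most $\mu$ on $B_1$. Bound $ab$ by $(2+\tU)(2+\tV)$ in \eqref{eq:upper}. The resulting inequality is affine in $(\tx,\tU)$ and in $(\ty,\tV)$ separately, so it passes to the convex hulls:
\begin{equation}\label{eq:hull}
\xi\cdot\zeta\le\phi_j(\xi)+\psi_j(\zeta)+\delta(2+\phi_j(\xi))(2+\psi_j(\zeta))\qquad\forall\xi,\zeta\in\R^n .
\end{equation}
Along a subsequence, $\phi_j$ and $\psi_j$ epi-converge to functions $\phi$ and $\psi$, and \eqref{eq:hull} gives $\psi^*\le\phi$.

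Conversely, let $\xi$ lie in a fixed ball and let $y$ be a partner of $\sX(\xi)$. By \eqref{eq:lower}, for some $\delta'\to0$ depending on the ball,
\[
\phi_j(\xi)\le\tU(\sX(\xi))\le\xi\cdot\ty-(1-\delta')\tV(y)+2\delta'\le(1-\delta')\,\psi_j^*\Big(\frac{\xi}{1-\delta'}\Big)+2\delta' .
\]
Since $\psi_j^*$ epi-converges to $\psi^*$, we get $\phi\le\psi^*$. So $\phi=\psi^*$ and $\psi=\phi^*$. Let $D,D^*\supset B_1$ be the interiors of their domains.

Since $\varrho\ge0$ on $\cY$, \eqref{eq:half} gives $1+\tilde\nu\cdot\zeta\ge-\delta(2+\psi_j(\zeta))$ for all $\zeta$, again by passing to the convex hull. Taking $\zeta\in B_1$, we see that $\tilde\nu$ is bounded, so we may assume $\tilde\nu\to\nu_\infty$. Then
\begin{equation}\label{eq:Dstar}
1+\nu_\infty\cdot\zeta>0\qquad\forall\zeta\in D^* .
\end{equation}
By \eqref{eq:half} once more, $\sY$ maps each compact subset of $D^*$ into $\Up$ for large $j$.

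\medskip
\emph{-- Step 3: Partners do not escape.}
Let $\xi_j\to\xi\in D$, and let $y$ be any partner of $x=\sX(\xi_j)$. For some $\rho,m>0$ and all large $j$, we have $\phi_j\le m$ on $B_{2\rho}(\xi)$. Apply \eqref{eq:hull} to $\xi_j+\rho\ty/|\ty|$ and $\ty$, and subtract \eqref{eq:lower}. This gives
\[
\tU(x)+\rho|\ty|\le m+o(1)(2+\tV(y)).
\]
By \eqref{eq:lower}, $\tV(y)\le C'(1+|\ty|)$ with $C'$ independent of $j$. Hence $\ty$, $\tU(x)$, and $\tV(y)$ are bounded. By pinching, $|y-y_0|=O(d)$, so $y=\sY(\ty)$. If $\ty\to\zeta$ along a subsequence, then
\[
\xi\cdot\zeta\le\phi(\xi)+\psi(\zeta)\le\liminf\tU(x)+\liminf\tV(y)\le\limsup(\tU(x)+\tV(y))\le\xi\cdot\zeta .
\]
Thus $\zeta\in\pa\phi(\xi)$ and $\tU(x)\to\phi(\xi)$. In particular, $\tU\circ\sX\to\phi$ locally uniformly in $D$. By the end of Step 2, the same argument applies to partners of $\sY(\zeta_j)$ when $\zeta_j\to\zeta\in D^*$, and $\tV\circ\sY\to\psi$ locally uniformly in $D^*$.

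\medskip
\emph{-- Step 4: The limit is quadratic.}
Restrict $\gamma$ to $B_{\rho_0}(x_0)\times B_{\rho_0}(y_0)$, push it forward by $(x,y)\mapsto(\tx,\ty)$, and divide by $g(y_0)h^{n/2}/|\det A|$. Call the result $\gamma_j$, and set
\[
\kappa_j:=\frac{f(x_0)(\det A)^2}{g(y_0)|\det M|}.
\]
On each fixed ball, the marginals of $\gamma_j$ have densities at most $(1+o(1))\kappa_j$ and $1+o(1)$. Here we use that $\sY$ takes values in $\Up$ in case (D1), and that $\gamma$ is concentrated on $\Om\times\Up$ in case (D2). By Step 3, the densities equal $(1+o(1))\kappa_j$ and $1+o(1)$ on compact subsets of $D$ and $D^*$, and the mass over such a subset stays in a bounded set. Applying this to $\overline B_{1/2}$ on both sides shows that $\kappa_j$ is bounded away from zero and infinity.

Along a subsequence, $\kappa_j\to\kappa$ and $\gamma_j$ converges locally weakly to a measure $\gamma_\infty$. Its marginals are absolutely continuous, with densities $\kappa$ on $D$ and $1$ on $D^*$. By Step 3, $\zeta\in\pa\phi(\xi)$ at every point $(\xi,\zeta)\in\spt\gamma_\infty$ with $\xi\in D$ or $\zeta\in D^*$. Such points lie in $\overline D\times\overline{D^*}$. As $\pa D$ and $\pa D^*$ are null sets, $(\nabla\phi)_\#(\kappa\mathbf 1_D)=\mathbf 1_{D^*}$.

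By Lemma~\ref{lem:liouville}, $\phi(\xi)=\frac12S\xi\cdot\xi$ and $D=D^*=\R^n$. Replace $A$ by $AS^{-1/2}$. Then $|A|+|A^{-1}|\le C\mu\Lambda^{1/2}$, and both $\tU\circ\sX$ and $\tV\circ\sY$ converge to $\frac12|\cdot|^2$ locally uniformly on $\R^n$.

\medskip
\emph{-- Step 5: Conclusion.}
By \eqref{eq:Dstar}, $\nu_\infty=0$, so (a) follows from \eqref{eq:half}. Part (b) follows from Lemma~\ref{lem:expansion}, because $\lambda(\sX(\xi),y_0)/\lambda_0\to1$.

For (c), apply \eqref{eq:upper} with $x=\sX(8\ty/|\ty|)$ to get $8|\ty|\le33+(1+o(1))\tV$ on $\cY$. If $y\in\cY\setminus\sY(B_R)$, then $|\ty|\ge20$ or $|y-y_0|\ge\rho_0$. In either case $\tV(y)\ge100$ for large $j$, by the last inequality or by pinching. So, for $\xi\in B_2$, Lemma~\ref{lem:expansion} gives
\[
\frac{\Phi(\sX(\xi),y)}{h\,\lambda(\sX(\xi),y_0)}\ge\tV-2|\ty|-o(1)(2+\tV)\ge\tfrac23\tV-9\ge\tfrac12(\tV+1).
\]
The other inequality in (c) is proved in the same way.
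\end{proof}

Next we show that admissibility passes to nearby pairs and to other heights.

\begin{proposition}\label{prop:step}
There are constants $c_0,\tau_0>0$ and $C_0\ge1$, with $C_0\tau_0\le1/16$ and $C_0(C_0\tau_0)^{\sigma/2}\le1/2$, such that for every $\tau\in(0,\tau_0]$ there is $\vep_\tau>0$ with the following property. If $(z_0,\Lambda,h)$ is $\vep$-admissible and $\vep\le\vep_\tau$, then $z_0$ is $(4n,4h)$-round. Moreover, if $z_1\in\Gamma$ and
\[
\min\{|x_1-x_0|,|y_1-y_0|\}\le c_0(h/\Lambda)^{1/2},
\]
then $z_1\in\Om\times\Up$, $|z_1-z_0|\le C_0(\Lambda h)^{1/2}$, and $(z_1,C_0\Lambda,\tau h)$ is $\vep$-admissible.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:flat} with $\mu=4n$, $R=20+4\sqrt n$, and $\eta\le\tau$ to be chosen. The maps $\sX$ and $\sY$ are $Cd$-Lipschitz. The sets $\sX(B_1)$ and $\sY(B_1)$ contain the closed balls of radius $c_0(h/\Lambda)^{1/2}$ about $x_0$ and $y_0$. Here $C$ and $c_0$ do not depend on $\tau$. Since $\Phi(z_1)=0$, parts (b) and (c) give $z_1=(\sX(\xi_1),\sY(\zeta_1))$ with $\xi_1,\zeta_1\in B_2$ and $|\xi_1-\zeta_1|^2\le2\eta$. In particular, $z_1\in\Om\times\Up$ and $|z_1-z_0|\le Cd$. Let $U_1,V_1,Q_1,P_1$ be the functions based at $z_1$.

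\emph{Pinching.} If $y=\sY(\zeta)$ with $\zeta\in B_R$, then (b) gives
\[
|y-y_1|^2\le Cd^2(|\zeta-\xi_1|^2+\eta)\le C\Lambda(V_1(y)+\tau h).
\]
For all other $y\in\cY$, the pinching of $z_0$ and (c) give $|y-y_1|^2\le C\Lambda(V(y)+h)\le C\Lambda V_1(y)$. The same bounds hold for $x$. So $z_1$ is $(C_0\Lambda,\tau h)$-pinched, with $C_0$ independent of $\tau$. We now fix $\tau_0$ as in the statement.

\emph{Roundness.} Let $t\in\{\tau,4\}$ and $m:=2\sqrt n$, and write $e_{-i}:=-e_i$. For $i=\pm1,\dots,\pm n$, set $x^i:=\sX(\xi_1+m\sqrt t\,e_i)$ and $y^i:=\sY(\zeta_1+m\sqrt t\,e_i)$. At these points $\lambda=\lambda_0+O(d)$. By (b) and Lemma~\ref{lem:expansion} at $z_1$,
\[
\frac{U_1(x^i)}{th}=\frac{m^2}2+o(1),\qquad\frac{V_1(y^j)}{th}=\frac{m^2}2+o(1),\qquad\frac{Q_1(x^i)\cdot P_1(y^j)}{th}=m^2e_i\cdot e_j+o(1),
\]
where $o(1)\to0$ as $\eta,\vep\to0$ with $\tau$ fixed. In particular, $Q_1(x^1),\dots,Q_1(x^n)$ are linearly independent. Define $A_1$ by $m(th)^{1/2}A_1e_i=Q_1(x^i)$ for $i>0$. In the corresponding coordinates \eqref{eq:coords}, the last identity gives first $\ty^j=me_j+o(1)$ for all $j$, and then $\tx^i=me_i+o(1)$ for all $i$. The convex hull of the points $me_i$ contains $B_2$. So $z_1$ is $(4n,th)$-round if $\eta$ and $\vep_\tau$ are small. The case $z_1=z_0$ and $t=4$ is the first assertion.

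\emph{Smallness.} The new radius is $d_1=(C_0\tau)^{1/2}d\le d/4$, and $C_0\Lambda d_1^\sigma\le\frac12\Lambda d^\sigma$. We have $\varrho(y_1)\ge\varrho(y_0)/2$ by (a). For small $\vep$ we also have $\dist(x_1,\pa\Om)\ge\frac12\dist(x_0,\pa\Om)$ and $\sqrt{d_1}+|z_1-z_0|\le\sqrt d$. Hence $(z_1,C_0\Lambda,\tau h)$ is $\vep$-small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Set $\vep_0:=\vep_{\tau_0}$. Let $(z_0,\Lambda,h)$ be $\vep_\tau$-admissible, and let $z_1$ be as in Proposition~\ref{prop:step}. By iteration,
\begin{equation}\label{eq:iterate}
(z_1,C_0^k\Lambda,\tau^kh)\ \text{ is $\vep_\tau$-admissible for every }k\ge1 .
\end{equation}
Along this sequence, $d$ and $\Lambda d^\sigma$ tend to zero. So every such $z_1$ is regular.

We first prove \eqref{eq:criterion}. By the previous paragraph, it is enough to show that $(z_0,\Lambda,h)$ is $\vep_0$-admissible. By Lemma~\ref{lem:weak}(a), $z_0$ is $(\Lambda,h')$-pinched for every $h'>0$, and it is $(C\Lambda,h')$-round with $A=\Id$ for all small $h'$. Proposition~\ref{prop:flat}(b), applied with $\mu=C\Lambda$, shows that $z_0$ is $(4n,h')$-round for all sufficiently small $h'$. The triple $(z_0,\Lambda,h')$ is $\vep_0$-small for every $h'\le h$. Starting from $h'=4^{-k}h$ with $k$ large and applying the first assertion of Proposition~\ref{prop:step} $k$ times, we find that $z_0$ is $(4n,h)$-round.

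Now let $z_0$ be regular and let $\tau\le\tau_0$. Choose an $\vep_\tau$-admissible triple $(z_0,\Lambda,h)$. By \eqref{eq:iterate}, all pairs $z_1\in\Gamma$ with $x_1$ near $x_0$ or $y_1$ near $y_0$ are regular. Since every point of $\Om$ or $\Up$ has a partner, the projections $\Om'$ and $\Up'$ of the set of regular pairs are open. For such a $z_1$, any $z_2\in\Gamma$, and any $k\ge1$, Proposition~\ref{prop:step} and \eqref{eq:iterate} give
\[
\min\{|x_2-x_1|,|y_2-y_1|\}\le c_0(\tau/C_0)^{k/2}(h/\Lambda)^{1/2}\quad\Longrightarrow\quad|z_2-z_1|\le C_0(C_0\tau)^{k/2}(\Lambda h)^{1/2}.
\]
So partners are unique, and $T$ and $T^{-1}$ are H\"older continuous near $x_0$ and $y_0$ with exponent $\log(C_0\tau)/\log(\tau/C_0)$. This exponent tends to $1$ as $\tau\to0$.
\end{proof}

\section{Higher Regularity}\label{sec:HR}

Here we show that every regular pair falls within the scope of the local theorem of \cite{J}.

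\begin{theorem}\label{thm:HR}
Let $z_0$ be regular. If $G$ is $C^{k+2,\alpha}$ near $(x_0,y_0,v(y_0))$, and $f$ and $g$ are $C^{k,\alpha}$ near $x_0$ and $y_0$, then $T$ is a $C^{k+1,\alpha}$ diffeomorphism near $x_0$.
\end{theorem}

We use \cite[Theorems 4.1 and 5.5]{J} in the following form. Let $\mathcal B:=B_8\times B_8\times(-64,64)$, and let $H$ be the dual of $G$, defined by $G(x,y,H(x,y,t))=t$. Suppose that $G,H\in C^{k+2,\alpha}(\mathcal B)$ satisfy the structure conditions on $\mathcal B$, and that \eqref{eq:system} is solvable whenever $(x,\nabla u,u)\in\mathcal B$. Let $u\in C^1(B_4)$ be $G$-convex with $B_{1/2}\subset T_u(\overline B_1)\subset B_2$. Suppose that $T_u$ pushes a $C^{k,\alpha}$ density $f$ on $\overline B_1$ to a $C^{k,\alpha}$ density $g$ on $T_u(\overline B_1)$. If
\[
\|G-x\cdot y+t\|_{C^{2,\alpha}(\mathcal B)}+\|H-x\cdot y+t\|_{C^{2,\alpha}(\mathcal B)}+\|f-1\|_{C^{0,\alpha}}+\|g-1\|_{C^{0,\alpha}}+\big\|u-\tfrac12|x|^2\big\|_{C^0(B_4)}
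\]
is small enough, then $u\in C^{k+2,\alpha}(B_{1/8})$.

\begin{proof}
Taking $\tau$ small and many iterations in \eqref{eq:iterate}, we find $(1/j)$-admissible triples $(z_0,\Lambda_j,h_j)$ with $h_j\to0$ and $\Lambda_j\le h_j^{-1/j}$. Let $A_j$ be given by Proposition~\ref{prop:flat}, with $\eta\to0$ and $R\to\infty$ slowly. Use the affine coordinates
\[
x=x_0+h_j^{1/2}M^{-1}A_j\xi,\qquad y=y_0+h_j^{1/2}A_j^{-T}\zeta .
\]
Since $\Lambda_j=h_j^{-o(1)}$, we have $\tx-\xi\to0$ and $\ty-\zeta\to0$ locally uniformly. Define $t_0(y)$ near $y_0$ by $G(x_0,y,t_0(y))=u(x_0)$, and set
\[
G_j(\xi,\zeta,t):=\frac{G(x,y,t_0(y)+h_jt)-G(x,y_0,v(y_0))}{\lambda_0h_j},\qquad u_j(\xi):=\frac{\Phi(x,y_0)}{\lambda_0h_j}.
\]
On any fixed ball and for large $j$, the function $u_j$ is $C^1$ and $G_j$-convex, and its transport map $T_j$ is $T$ written in the new coordinates. By Proposition~\ref{prop:flat}(b) and (c), $u_j\to\frac12|\xi|^2$ and $T_j,T_j^{-1}\to\Id$ locally uniformly.

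We have $G_j(\cdot,0,0)=G_j(0,\cdot,0)=0$, and at the origin $D_tG_j=-1$ and $D_{\xi\zeta}G_j=\Id$. The remaining second derivatives at the origin, and the $C^{0,\alpha}$-seminorms of all second derivatives on fixed balls, are $O(\Lambda_j^{1+\alpha/2}h_j^{\alpha/2})=o(1)$. Hence $G_j\to\xi\cdot\zeta-t$ in $C^{2,\alpha}_{\rm loc}$. By the inverse function theorem, the same holds for the duals, and the structure and solvability conditions hold on $\mathcal B$ for large $j$.

The map $T_j$ pushes $f(x)/f(x_0)$ to a constant multiple of $g(y)/g(y_0)$. The constant tends to $1$ because $T_j$ and $T_j^{-1}$ tend to the identity. So both densities tend to $1$ in $C^{0,\alpha}_{\rm loc}$. The quoted theorem now applies for large $j$, and $u$ is $C^{k+2,\alpha}$ near $x_0$. By \eqref{eq:system} and (G-Nondeg), $T$ is $C^{k+1,\alpha}$ near $x_0$. Finally, $|\det\nabla T|=f/g(T)>0$.
\end{proof}

\section{Riemannian Manifolds}\label{sec:manifold}

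\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
Let $\M$ be the manifold, and put $c:=-\dist^2/2$. By \cite{Mc}, the optimal plan $\gamma_\M$ is induced by a map, and there are Lipschitz functions $u$ and $v$, each the $c$-transform of the other, with $u(x)+v(y)\ge c(x,y)$ and with equality on $\Gamma_\M:=\spt\gamma_\M$. In a coordinate ball there is $C_2$ such that the functions $c(\cdot,y)+C_2|\cdot|^2$ are uniformly convex, uniformly in $y\in\M$. Hence so is $u+C_2|\cdot|^2$.

\medskip
\emph{-- Step 1: The cut locus.}
Let $Z$ be the set of points $x$ that have a partner $y$ in their cut locus. We claim that for each $x\in Z$ there are a vector $w$ and $c_x>0$ such that, in coordinates,
\begin{equation}\label{eq:cut}
u(x+rw)+u(x-rw)-2u(x)\ge c_xr^{4/3}\qquad\text{for small }r>0 .
\end{equation}
This quantifies an observation of \cite{CMS}. If two minimizing geodesics join $x$ to $y$, then $u$ has two subgradients at $x$, and \eqref{eq:cut} is clear. Otherwise, $y$ is conjugate to $x$ along the minimizing geodesic. Let $m$ be its midpoint, and set $F(x',m'):=\dist^2(x',m')+\dist^2(m',y)$. This function is smooth near $(x,m)$, and $u(x')\ge-v(y)-F(x',m')$, with equality at $(x,m)$.

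The function $F(x,\cdot)$ has a minimum at $m$. Its Hessian there vanishes on the value $e\ne0$ at $m$ of a Jacobi field that is zero at both ends. So $F(x,m+te)=F(x,m)+O(t^4)$. The vector $w:=D_xD_mF(x,m)e$ is nonzero, because $m$ is not in the cut locus of $x$. For $t=\epsilon r^{1/3}$, Taylor's formula gives
\[
F(x\pm rw,m\mp te)=F(x\pm rw,m)-\epsilon|w|^2r^{4/3}+O(\epsilon^4r^{4/3}+r^{5/3}).
\]
Fixing $\epsilon$ small and adding the two identities proves \eqref{eq:cut}.

By \eqref{eq:meanvalue}, the locally finite measure $\Delta(u+C_2|\cdot|^2)$ has positive upper $(n-2/3)$-density at each point of $Z$. Therefore $\dim_{\mathcal H}Z\le n-2/3$.

\medskip
\emph{-- Step 2: Localization.}
Consider a pair in $\Gamma_\M$ off the cut locus. Choose closed coordinate balls $B$ and $B'$ about its two points such that $c$ is smooth, twisted, and nondegenerate near $B\times B'$. Let $\Om$ and $\Up$ be the concentric open balls of half the radius.

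Suppose that $(x,y)\in\Gamma_\M$ with $x\in B$ and $y\notin B'$, and let $p$ be the initial covector of a minimizing geodesic from $x$ to $y$. Then $\pi:=p+2C_2x$ is a subgradient of $u+C_2|\cdot|^2$ at $x$. Let $\Pi$ be the closure of the set of these $\pi$, and let $\cY$ be the disjoint union of $B'$ and a translated copy of $\Pi$. For $x\in B$ and $\pi\in\Pi$, define
\[
c(x,\pi):=\pi\cdot x-C_2|x|^2,\qquad v(\pi):=\max_{B}\,(c(\cdot,\pi)-u).
\]
Define $\cX=B\sqcup\Pi^*$, and extend $c$ and $u$, in the symmetric way. On $\Pi^*\times\Pi$, let $c$ be a very negative constant. Then $G=c-t$ extends to a smooth function, and (S1) holds with $\sigma=2$.

For $\gamma_\M$-almost every pair the minimizing geodesic is unique. Replacing each distant partner by the corresponding point of $\Pi$ or $\Pi^*$ thus carries the restriction of $\gamma_\M$ to $(B\times\M)\cup(\M\times B')$ to a measure $\gamma$ that satisfies (S2).

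To check (S3), let $z_0\in\Gamma\cap(\overline\Om\times\overline\Up)$. Suppose that $\pi\in\Pi$ satisfies $\Phi(x_0,\pi)=0$ and $D_xc(x_0,\pi)=D_xc(x_0,y_0)$. By strict convexity, $\pi$ is a subgradient at no other point of $B$. So $\pi=p+2C_2x_0$ for a covector $p$ whose geodesic ends outside the interior of $B'$. But $p=D_xc(x_0,y_0)$, so this geodesic ends at $y_0$, a contradiction. The same argument applies to $\Pi^*$, and the rest of (S3) holds because $c$ is twisted and nondegenerate on $B\times B'$.

\medskip
\emph{-- Step 3: Conclusion.}
The pairs of $\Gamma_\M$ off the cut locus are covered by countably many compact sets $K\times L\subset\Om\times\Up$ taken from such configurations. By Theorems~\ref{thm:eps} and \ref{thm:HR}, the optimal map is a homeomorphism, with the stated regularity, from the union of the sets $\Om'$ onto the union of the sets $\Up'$. The complement of the first union is covered by $Z$ and by countably many sets $\Sing$ as in Theorem~\ref{thm:main}(i). The proof of that part holds in any configuration, so these sets have dimension at most $n-2/3$. The second complement is handled symmetrically.
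\end{proof}

\section{Optimality of the Exponent}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Consider the symmetric Cantor set in $[0,1]$ whose $m$-th generation has $2^{m-1}$ gaps of length $\ell_m:=12\pi^{-2}\,2^{-m}m^{-2}$. These lengths add up to $1$. Fix a smooth function $\chi$ that is positive on $(1/4,3/4)$, vanishes elsewhere, and has integral $1$.

Define a convex function $k$ with $k(0)=k'(0)=0$ as follows. On a gap $(a,a+\ell_m)$, let
\[
k''(\xi):=\ell_m^\sigma\,\chi\big((\xi-a)/\ell_m\big),
\]
and let $k''=0$ on the Cantor set. Outside $[0,1]$, let $k''$ be smooth and positive, vanishing to infinite order at $0$ and $1$, constant for $|\xi|\ge2$, and large enough that $k'(2)>2$ and $k'(-2)<-2$. Then $k\in\C^{2+\sigma}_{\rm loc}(\R)$.

The function $k'$ increases by $\ell_m^{1+\sigma}$ across each gap of generation $m$, and it is constant near both ends of the gap. Let $\mathcal K\subset[0,1]$ be the closure of the set of values that $k'$ takes on intervals of constancy. It is the symmetric null Cantor set with $2^{m-1}$ gaps of length $\ell_m^{1+\sigma}$ in generation $m$. Its $2^m$ intervals of generation $m$ have length comparable to $\ell_m^{1+\sigma}$ and are separated by at least this amount. The mass distribution principle gives
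\[
\dim_{\mathcal H}\mathcal K=\lim_{m\to\infty}\frac{\log2^m}{\log\ell_m^{-1-\sigma}}=\frac1{1+\sigma}.
\]
Let $k^*$ be the Legendre transform of $k$, and set $w(a):=(k^*)'(2a)$. This function is nondecreasing, $|w|<2$ on $(-1,1)$, and the closure of its set of jumps is $\mathcal K/2$.

Write $x=(x_1,x_2,x')$ and $y=(y_1,y_2,y')$, and define
\[
c(x,y):=(y_1-x_1)(x_2+y_2)-k(y_1-x_1)+x'\cdot y',\qquad u(x):=\tfrac12k^*(2x_2)+\tfrac12|x'|^2 .
\]
We have
\[
D_xc=\big(k'(y_1-x_1)-x_2-y_2,\ y_1-x_1,\ y'\big),\qquad D_yc=\big(x_2+y_2-k'(y_1-x_1),\ y_1-x_1,\ x'\big).
\]
These maps are injective in $y$ and in $x$ respectively, with Jacobian determinant $\pm1$. So $G=c-t$ satisfies the structure conditions on $\R^{2n+1}$. By the convexity of $k^*$,
\begin{equation}\label{eq:example}
c(x,y)\le k^*(x_2+y_2)+x'\cdot y'\le u(x)+u(y),
\end{equation}
with equality when $y=x+\xi e_1$ and $\xi\in\pa k^*(2x_2)$. Hence $u$ is $G$-convex and
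\[
T_u(x)=x+w(x_2)e_1 .
\]
This shear preserves Lebesgue measure. The closure of its set of discontinuities in $\{|x_2|<1\}$ is $\{2x_2\in\mathcal K\}$, which has dimension $n-1+1/(1+\sigma)=n-\sigma/(1+\sigma)$. It remains to choose the domains. Let $B'_\rho$ denote the ball of radius $\rho$ in the variables $(x_2,x')$.

For (a), take $\Om:=(-5,5)\times B'_1$ and
\[
\Up:=\big\{y:(y_2,y')\in B'_1,\ \ w(y_2^+)-5<y_1<w(y_2^-)+5\big\}.
\]
The set $\Up$ is open and agrees with $T_u(\Om)$ up to a null set. All partners of points of $K:=[-1,1]\times\overline{B'}_{3/4}$ lie in $L:=[-3,3]\times\overline{B'}_{3/4}\subset\Up$.

For (b), let $x_1$ and $y_1$ vary in $\R/2\pi\mathbb Z$, and represent $\xi=y_1-x_1$ in $[-\pi,\pi)$. Multiply the first two terms of $c$ by a smooth cutoff in $\xi$, with values in $[0,1]$, that equals $1$ for $|\xi|\le5/2$ and vanishes for $|\xi|\ge3$. Since $k^*\ge0$, \eqref{eq:example} still holds. The structure conditions hold on $\fg:=\{|\xi|<5/2\}$, and $T_u$ preserves $(\R/2\pi\mathbb Z)\times B'_1$. The volume-preserving embedding
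\[
x\mapsto\big(\sqrt{2x_2+4}\,\cos x_1,\ \sqrt{2x_2+4}\,\sin x_1,\ x'\big)
\]
identifies this set with a smooth solid torus $\Om=\Up$ in $\R^n$. The structure conditions are invariant under changes of coordinates.
\end{proof}

\begin{remark}\label{rmk:boundary}
Part (ii) of Theorem~\ref{thm:main} fails for arbitrary open sets, even when $G=x\cdot y-t$. Let $\mathcal K\subset[0,1]$ be a null Cantor set of dimension one. Let $w$ be bounded, nondecreasing, and constant on each gap of $\mathcal K$, with jumps dense in $\mathcal K$. The map $x\mapsto x+w(x_1)e_1$ is the gradient of a convex function. It carries Lebesgue measure on $(0,1)^n$ to Lebesgue measure on an open union of boxes, and the closure of its set of discontinuities has dimension $n$.
\end{remark}

\end{document}
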